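\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\tchi}{\widetilde{\chi}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title[Coherent cohomology beyond Shimura varieties]{Algebraicity of coherent cohomology beyond Shimura varieties: period domains of K3 type}
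\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the coherent cohomology of an anisotropic arithmetic quotient of the period domain of $\SO(3,n)$ has a canonical $\Qb$-structure in all degrees below $n$, although the quotient is not algebraic and the group has no Shimura variety for $n\geq 3$. The structure is compatible with Hecke operators, cup products and restriction to Shimura subvarieties. It comes from a weak Lefschetz theorem, in which the Noether--Lefschetz divisors play the role of a hyperplane section.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Most of what is known about the arithmetic of automorphic forms starts from a rational structure on a cohomology group. For an automorphic vector bundle on a Shimura variety, Su \cite{Su} proved that
\begin{equation}\label{Su}
H^i(\mathrm{Sh}_{\mathbb{K},\Sigma},\widetilde{W}^{\mathrm{can}})\cong H^i_{(\mathfrak{p}_h,K_h)}(\mathcal{A}(G)^{\mathbb{K}}\otimes W),
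\end{equation}
where $\mathcal{A}(G)$ is the space of automorphic forms and $\mathfrak{p}_h$ is the parabolic subalgebra attached to the Shimura datum. The left side is defined over a number field \cite{Harris,Milne}, so the right side is too. Rational structures of this kind give the algebraicity of Hecke eigenvalues for non-degenerate limits of discrete series \cite{BHR}, and they are needed even to define the de Rham periods of an automorphic form.

The right side of (\ref{Su}) makes sense for many parabolic subalgebras that do not come from Shimura data. It then computes the \emph{automorphic cohomology} of a quotient of a non-classical flag domain, a subject that begins with Griffiths and Schmid \cite{GS}. Such quotients are not algebraic \cite{GRT}. Carayol \cite{Car98} found that their cohomology nevertheless contains representations which ought to be arithmetic. This raises the problem of giving automorphic cohomology a $\Qb$-structure in the absence of an algebraic variety; see \cite{Car05,GGK,GK}. The results of \cite{Car05,GGK} concern groups of Hermitian type, and classes obtained by Penrose transform from a Shimura variety for the same group. For groups without Shimura varieties, the closest results we know are due to Pollack, who works with Fourier expansions. He proved that cuspidal quaternionic modular forms on exceptional groups have an algebraic structure \cite{Pol24}, and that certain Eisenstein series on $\SO(3,n)$ have algebraic coefficients \cite{Pol19}.

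The aim of this paper is to solve the problem below the middle degree for an infinite family of non-Hermitian groups, with no condition on the weight. Let $V$ be an anisotropic quadratic space over a totally real field, of signature $(3,n)$ at one real place and definite at the others. Let
\[D=\{[z]\in\mathbb{P}(V_\C):(z,z)=0,\ (z,\overline z)>0\}.\]
For $n=19$ this is the period domain of all complex K3 surfaces, projective or not. A congruence subgroup $\Gamma$ acts ergodically on $D$ (compare \cite{Verbitsky}), so $\Gamma\backslash D$ is not even Hausdorff. Still, the equivariant cohomology of a homogeneous vector bundle $\cW$ is finite-dimensional, lives in degrees $0\leq i\leq 2n+1$, and satisfies the analogue of (\ref{Su}):
\[H^i_\Gamma(D,\cW)\cong H^i_{(\fq,K_q)}(\mathcal{A}(\Gamma\backslash G)\otimes W).\]
Our main result is the following (see Theorem \ref{main}).

\begin{Thm*}
For every $i<n$, every $\Gamma$ and every homogeneous vector bundle $\cW$ defined over $\Qb$, the space $H^i_\Gamma(D,\cW)$ has a canonical $\Qb$-structure. These structures are preserved by Hecke operators, by homogeneous differential operators, by cup products of total degree less than $n$, and by restriction to the coherent cohomology of the Noether--Lefschetz Shimura varieties in $\Gamma\backslash D$.
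\end{Thm*}

The range of degrees contains tempered cohomology. When $n\geq 4$ is even, every discrete series $L$-packet of $\SO(3,n)$ has a member that contributes to it, and so do infinitely many limits of discrete series with singular infinitesimal character (Proposition \ref{LDS}). The latter are invisible in Betti cohomology, and we obtain the algebraicity of their Hecke eigenvalues geometrically (Corollary \ref{Hecke}). Those eigenvalues could also be approached by endoscopic transfer to a Hermitian inner form. Such a transfer says nothing about the rationality of individual classes, of their products or of their restrictions.

The reason behind the theorem is geometric. A rational vector $x$ of positive length defines a divisor $D_x=x^\perp\cap D$, and the quotient of $D_x$ by its stabiliser is a Shimura variety. These Noether--Lefschetz divisors are dense in $D$ and have negative normal bundles. We show that together they behave like a hyperplane section (see Theorem \ref{Lefschetz}).

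\begin{Thm*}
After passing to a congruence subgroup of $\Gamma$, there is a simplicial projective variety $Y_\bullet$, made of intersections of Noether--Lefschetz divisors, such that restriction to its formal neighbourhood
\[H^i_\Gamma(D,\cW)\rightarrow\varprojlim_N H^i(Y_\bullet,\cW/I^N\cW)\]
is bijective for $i<n$ and injective for $i=n$.
\end{Thm*}

We do not obtain a rational structure in the two middle degrees $n$ and $n+1$. This is a real limitation: for $n=1$ those degrees contain the base changes of Maass forms of eigenvalue $\frac14$ (Remark \ref{Maass}), about whose algebraicity we prove nothing. We also do not treat isotropic $V$.

The proof has three steps. We first replace $\Gamma\backslash D$ by a compact manifold $M$, which is foliated by hyperbolic spaces and has a transverse complex structure. The preimage of a Noether--Lefschetz divisor is dense in $M$, so we truncate it along the leaves. Averaging over Hecke translates, we construct a potential with logarithmic poles on the truncated divisors which is strictly plurisubharmonic on suitable transversals. The averaging is that of Burger and Sarnak \cite{BS}; equidistribution of this kind underlies the injectivity theorems for Shimura varieties in \cite{HL,Venky}.

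The second step is a Kodaira--Serre vanishing theorem for powers of the ideal sheaf of the truncated divisors. This sheaf jumps along the leaves, so it is not a line bundle. We adapt the disc bundle and the bumping method of Andreotti and Grauert \cite{AG}, in a form that can be checked on one transversal at a time.

In the third step we identify the cohomology of the formal neighbourhood with the hypercohomology of a complex of automorphic vector bundles on $Y_\bullet$, to which canonical models apply. The model for this step is Grothendieck's Lefschetz theory \cite{SGA2}. The outcome can also be read as an automatic convergence theorem for higher cohomology, in the spirit of \cite{BR,Pol24}.

Section \ref{s1} introduces the cohomology groups and the varieties $Y_\bullet$. Sections \ref{s2}, \ref{s3} and \ref{s4} carry out the three steps. Section \ref{s5} proves the main theorem and its consequences for automorphic representations.

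\section*{Notations and conventions}

We view $\Qb$ as a subfield of $\C$. Let $F\subseteq\R$ be a totally real number field and $n\geq1$. Let $V$ be a quadratic space over $F$ such that $V_\R:=V\otimes_F\R$ has signature $(3,n)$ and $V$ is definite at the other real places. We assume that $V$ is anisotropic, which is automatic if $F\neq\Q$. Put
\[\bG:=\mathrm{Res}_{F/\Q}\SO(V),\qquad G:=\bG(\R)^\circ,\qquad G_\Q:=\bG(\Q)\cap G.\]
Thus $G$ is the product of $\SO(3,n)^\circ$ and a compact group, and $G_\Q$ is dense in $G$. By a \emph{congruence subgroup} we mean a group $\Gamma=G_\Q\cap\mathbb{K}$ with $\mathbb{K}\subseteq\bG(\mathbb{A}_f)$ neat, compact and open. It is a cocompact lattice in $G$.

For a sheaf $\cF$ and a locally closed subset $Z$, we write $\cF_Z$ for the extension by zero of the topological restriction of $\cF$ to $Z$. An inverse system is \emph{pro-zero} if each term receives the zero map from some later term. A constant is \emph{absolute} if it depends only on $n$. We abbreviate plurisubharmonic to psh.

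\section{Automorphic cohomology of period domains of K3 type}\label{s1}

In this section we define the analytic and the algebraic cohomology groups that will be compared.

\subsection{The period domain}

Let $\check D\subseteq\mathbb{P}(V_\C)$ be the quadric $(z,z)=0$, of dimension $n+1$, and let $D$ be the open subset $(z,\overline z)>0$. We normalise representatives of points of $D$ by $(z,\overline z)=2$. Then $\mathrm{Re}\,z,\mathrm{Im}\,z$ is an orthonormal basis of a positive plane $P_z\subseteq V_\R$. A \emph{homogeneous vector bundle} is a $\bG_{\Qb}$-equivariant algebraic vector bundle $\cW$ on $\check D_{\Qb}$. We use the same letter for its sheaf of holomorphic sections on $D$, and write $H^i_\Gamma(D,\cW)$ for equivariant sheaf cohomology.

Orient the positive $3$-planes of $V_\R$ continuously. Let $\tD$ be the set of pairs $q=(z,e)$, where $z\in D$ and $e\perp P_z$ is a vector with $(e,e)=1$ such that $(\mathrm{Re}\,z,\mathrm{Im}\,z,e)$ is positively oriented. The group $G$ acts transitively on $\tD$ with compact stabilisers $K_q$. The fibres of $\varpi:\tD\to D$ are hyperbolic $n$-spaces. Hence
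\[M:=\Gamma\backslash\tD\]
is a compact manifold, and $H^i_\Gamma(D,\cW)=H^i(M,\varpi^{-1}\cW)$. We identify $\Gamma$-equivariant objects on $\tD$ with objects on $M$.

Fix $q=(z,e)$. Let $\fq$ be the stabiliser of $z$ in the complexified Lie algebra of $G$, and $W$ the fibre of $\cW$ at $z$. Let $K\supseteq K_q$ be the maximal compact subgroup preserving $P_z\oplus\R e$, and $\mathcal{A}(\Gamma\backslash G)$ the space of $K$-finite automorphic forms.

\begin{Prop}\label{aut}
The space $H^i_\Gamma(D,\cW)$ is finite-dimensional, and is Hecke-equivariantly isomorphic to $H^i_{(\fq,K_q)}(\mathcal{A}(\Gamma\backslash G)\otimes W)$.
\end{Prop}

\begin{proof}
Locally $\varpi$ is the projection $\C^{n+1}\times\R^n\to\C^{n+1}$. So $\varpi^{-1}\cW$ is resolved by the elliptic complex of fine sheaves with differential $\overline\partial+d$. Its global sections form the complex $\mathrm{Hom}_{K_q}(\bigwedge^\bullet(\fq/\mathfrak{k}_q),C^\infty(\Gamma\backslash G)\otimes W)$. By Hodge theory the cohomology is finite-dimensional. It is the direct sum of the cohomology of the spaces $\pi^\infty$ of smooth vectors in the irreducible summands $\pi$ of $L^2(\Gamma\backslash G)$.

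It remains to see that the quotient $E$ of $\pi^\infty$ by its $K$-finite vectors contributes nothing. By the Hochschild--Serre spectral sequence it suffices that $H^*_{(\fq\cap\mathfrak{k},K_q)}(E\otimes W')=0$ for irreducible finite-dimensional $W'$. By the Casselman--Osborne lemma the Casimir element of $K$, acting through $E$, acts on this space by a scalar. But the Casimir element minus any scalar is invertible on $E$.
\end{proof}

\subsection{Noether--Lefschetz arrangements}\label{NL}

Let $\mathcal{U}:=\{x\in V_\R:(x,x)=1\}/\pm1$. A \emph{polarisation} is an element of $\mathcal{U}$ proportional to a vector of $V$. For $x\in\mathcal{U}$ define functions on $\tD$ and a closed subset of $\tD$ by
\[r_x(z,e):=|(x,z)|,\qquad u_x(z,e):=|(x,e)|,\qquad N_x:=\{r_x\leq1,\ u_x\leq8\}.\]

\begin{Def}
An \emph{arrangement} is a $\Gamma$-stable set $\cX$ of polarisations with finitely many orbits. A \emph{radius} is a $\Gamma$-invariant function $c:\cX\to(3,5)$. The \emph{truncated divisor} of $x\in\cX$ is
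\[Z_x:=\{r_x=0,\ u_x\leq c_x\}\subseteq\tD.\]
\end{Def}

An arrangement is a closed discrete subset of $\mathcal{U}$, because $V$ is definite at the other places. The positive definite majorant attached to $P_z\oplus\R e$ takes the value $2r_x^2+2u_x^2-1$ on $x$. Therefore the family $(N_x)_{x\in\cX}$ is locally finite. Since $M$ is compact, only finitely many $\Gamma$-orbits of subsets $S\subseteq\cX$ have $\bigcap_{x\in S}N_x\neq\emptyset$.

For a nonempty finite set or tuple $S$ of polarisations, put
\[D_S:=\{z\in D:z\perp S\},\qquad Z_S:=\textstyle\bigcap_{x\in S}Z_x.\]
Suppose that $D_S\neq\emptyset$. Then $S^\perp\subseteq V$ has signature $(2,n')$ with $0\leq n'\leq n$. The ideal sheaf $I_S$ of the submanifold $D_S$ is generated by local equations $\ell_x$ of the $D_x$, $x\in S$, which we take to be linear forms. By neatness, the stabiliser $\Gamma_S$ of the tuple $S$ is $\Gamma\cap\SO(S^\perp)$. Hence $\Gamma_S\backslash D_S$ is a union of two connected Shimura varieties for $\mathrm{Res}_{F/\Q}\SO(S^\perp)$. They are smooth and projective.

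The fibres of $Z_S\to D_S$ are intersections of closed balls in hyperbolic space, and they are isometric to one another. So if $Z_S\neq\emptyset$, this map is proper with contractible fibres. Define a simplicial complex manifold by
\[Y_p=Y_p(\Gamma,\cX,c):=\Gamma\Big\backslash\coprod_{S\in\cX^{p+1},\ Z_S\neq\emptyset}D_S.\]
Each $Y_p$ has finitely many components. The sheaves $\cW/I_S^N\cW$ form a sheaf on $Y_\bullet$, and we put
\[H^i_N(\Gamma,\cX,c;\cW):=H^i(Y_\bullet,\cW/I^N\cW).\]
This space receives a restriction map from $H^i_\Gamma(D,\cW)$.

We use the theory of canonical models in the following form (\cite[Theorem 4.8]{Harris}, \cite[III.4--5]{Milne}). A connected Shimura variety of neat level has a canonical model over $\Qb$. So does the automorphic vector bundle attached to a homogeneous bundle over $\Qb$ on the compact dual. These models are compatible with tensor products, with homogeneous differential operators defined over $\Qb$, with change of level and with morphisms of Shimura data.

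\begin{Prop}\label{alg}
The space $H^i_N(\Gamma,\cX,c;\cW)$ is finite-dimensional and has a natural $\Qb$-structure. The following maps are defined over $\Qb$:
\begin{itemize}
\item those induced by decreasing $\Gamma$, $\cX$, $c$ or $N$, or by translating by $G_\Q$;
\item cup products;
\item the map $H^i_{N+d}(\cW)\to H^i_N(\cW')$ induced by a homogeneous differential operator of order $d$ defined over $\Qb$;
\item restriction to $H^i(\Gamma_x\backslash D_x,\cW|_{D_x})$ for $x\in\cX$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $\mathcal{P}^j$ be the homogeneous bundle of $j$-jets of sections of $\cW$ on $\check D$, with $\mathcal{P}^j=0$ for $j<0$. Pull the Spencer complex back to $D_S$:
\begin{equation}\label{Spencer}
\mathcal{P}^{N-1}|_{D_S}\rightarrow\Omega^1_{D_S}\otimes\mathcal{P}^{N-2}|_{D_S}\rightarrow\Omega^2_{D_S}\otimes\mathcal{P}^{N-3}|_{D_S}\rightarrow\cdots.
\end{equation}
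This complex resolves $\cW/I_S^N\cW$. Indeed, trivialise $\cW$ and choose coordinates $(y,w)$ with $D_S=\{w=0\}$. Then (\ref{Spencer}) is a direct sum, over the monomials $w^\alpha$ with $|\alpha|<N$, of Spencer complexes of $\cO_{D_S}$ of order $N-1-|\alpha|$. Each of those resolves $\cO_{D_S}$.

The terms of (\ref{Spencer}) are automorphic vector bundles on $\Gamma_S\backslash D_S$, and the differentials are homogeneous differential operators over $\Qb$. The structure maps of $Y_\bullet$ come from inclusions of Shimura data and conjugation by elements of $\Gamma$. So $Y_\bullet$ and the complex (\ref{Spencer}) on it are defined over $\Qb$. By GAGA, applied to each term on each $Y_p$, the algebraic hypercohomology is a $\Qb$-structure on $H^i_N$. All the listed maps come from maps or pairings of the complexes (\ref{Spencer}) that are defined over $\Qb$.
\end{proof}

\section{Ample arrangements}\label{s2}

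In this section we construct a potential for a sufficiently large arrangement. A function on $\tD$ has a Levi form only after a transversal to the fibres of $\varpi$ has been chosen, and we have to control the dependence on that choice.

\subsection{Levi forms along slices}

For $q=(z,e)\in\tD$, identify $T_zD$ with $P_z^\perp\otimes\C$ and give it the norm $|\xi|^2=2|(\xi,e)|^2-(\xi,\overline\xi)$. Let $\mathbb{S}$ be the $G$-space of pairs $(q,\xi)$ with $|\xi|=1$, and put $\theta_x:=|(x,\xi)|$.

A \emph{slice} through $q$ is a germ of a smooth section $s$ of $\varpi$ with $s(z)=q$. For a function $f$ near $q$, let $\partial_sf$ and $\Lambda_sf$ be the values at $\xi$ of the $(1,0)$-differential and of the Levi form of $f\circ s$. The function $r=r_x$ comes from $D$, so for it the slice is irrelevant. Where $r>0$ we have $|\partial r|=\theta/2$ and $|\Lambda\log r|\leq1$. For a smooth function $h$,
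\begin{equation}\label{chain}
\Lambda\,h(\log r)=h''(\log r)\frac{\theta^2}{4r^2}+h'(\log r)\,\Lambda\log r.
\end{equation}

For $z'$ near $z$ there is a unique small $X\in\mathfrak{so}(V_\R)$ that exchanges $P_z$ and $P_z^\perp$ and satisfies $\exp(X)z=z'$. Put $\tau(z'):=\exp X$. The \emph{standard slice} through $q$ is $z'\mapsto(z',\tau(z')e)$. We write $\partial$ and $\Lambda$ for derivatives along it; they commute with the action of $G$. On $N_x\cap\{u_x\geq1\}$ we have, with absolute constants,
\begin{equation}\label{du}
\partial u_x=O(r_x),\qquad\Lambda u_x=O(r_x+\theta_x).
\end{equation}
To see this, fix $q$, so that $x$ ranges over a compact set. By smoothness in $x$ it is enough to treat $r_x=0$. Then $(x,Xe)=0$, so $\partial u_x=0$. Moreover $\tau(z')$ fixes $x$ for $z'\in D_x$. Hence the Levi form of $u_x$ vanishes on $T_zD_x=\{\theta_x=0\}$, and so it is $O(\theta_x)$.

Fix smooth functions $\beta,\chi,\tchi:\R\to[0,1]$ that equal $1$ up to $\frac12,2,6$ and vanish from $1,3,7$ onwards, respectively. The \emph{potential} of $x$ is
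\[\varphi_x:=\beta(r_x)\big(\tchi(u_x)\,r_x-\chi(u_x)\log r_x\big).\]
The term $\tchi r$ is there because its Levi form, of size $\theta^2/r$, absorbs the errors caused by the cutoff $\chi$.

Fix also a smooth convex function $\kappa$ with $\kappa(t)=t$ for $t\geq0$ and $\kappa(t)=-1$ for $t\leq-2$. For $0<\eta<\frac14$ put
\[L_\eta(r):=\log\eta+\kappa(\log(r/\eta)),\qquad j_x:=L_\eta(r_x)-\log r_x.\]
Then $L_\eta(r_x)$ is smooth, $j_x\geq0$, and $j_x=0$ where $r_x\geq\eta$.

\begin{Lem}\label{near}
There is an absolute constant $C_0$ with the following property. Suppose that $0<r_x(q)<\frac12$. Let $C,\Theta\geq0$, and let $s$ be a slice through $q$ which, if $2\leq u_x(q)\leq7$, satisfies
\begin{equation}\label{control}
|\partial_su_x-\partial u_x|\leq C\eta,\qquad|\Lambda_su_x-\Lambda u_x|\leq C(\eta+\Theta).
\end{equation}
Let $\epsilon\in\{0,1\}$ with $\epsilon\geq\chi(u_x(q))$. Then
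\[\Lambda_s\big(\varphi_x+(\epsilon-\chi(u_x))j_x\big)\geq\tchi(u_x)\frac{\theta_x^2}{8r_x}-C_0-C'|\log\eta|(\eta+\Theta),\]
where $C'$ depends only on $C$, and $C'=0$ if $C=0$. In particular $\Lambda\varphi_x\geq-C_0$.
\end{Lem}

\begin{proof}
We drop the index $x$. The function in question is
\[\tchi(u)\,r+(\epsilon-\chi(u))L_\eta(r)-\epsilon\log r.\]
By (\ref{chain}) and the convexity of $\kappa$, the terms of its Levi form in which $u$ is not differentiated add up to at least $\tchi\theta^2/4r-3$.

Put $R=\max(r,\eta)$. Then $|L_\eta|\leq1+|\log R|$ and $\partial L_\eta=O(\theta/R)$. Also $\tchi=1$ on the support of $\chi$. So by (\ref{du}) and (\ref{control}) the other terms are bounded in absolute value by
\[C_1+C_1\tchi\,\theta(1+|\log r|)+C_2\tchi\,\frac{\eta\theta}{R}+C_2|\log\eta|(\eta+\Theta).\]
Here $C_1$ is absolute, while $C_2$ depends only on $C$ and vanishes with it. Finally,
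\[C_1\theta(1+|\log r|)\leq\frac{\theta^2}{16r}+4C_1^2\,r(1+|\log r|)^2,\qquad C_2\frac{\eta\theta}{R}\leq\frac{\theta^2}{16r}+4C_2^2\,\eta.\]
This proves the inequality. For the last assertion take the standard slice and $\eta<r$.
\end{proof}

\subsection{Positivity on average}

Let $dx$ be a $G$-invariant measure on $\mathcal{U}$.

\begin{Lem}\label{minorant}
There are $r_0\in(0,\frac14)$ and a continuous $G$-invariant function $\Phi(x,q,\xi)$ on $\mathcal{U}\times\mathbb{S}$, vanishing for $q\notin N_x$, such that:
\begin{itemize}
\item[(i)] $\Phi\leq\Lambda\varphi_x$ where $r_x\geq r_0$;
\item[(ii)] $\Phi=-C_0\,\tchi(u_x-1)$ where $r_x\leq r_0$;
\item[(iii)] $\int_{\mathcal{U}}\Phi(x,q,\xi)\,dx>0$ for all $(q,\xi)\in\mathbb{S}$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $\varphi^\eta_x$ be obtained from $\varphi_x$ by replacing $r_x$ with $\exp L_\eta(r_x)$. It is smooth, and compactly supported in $x$ for fixed $q$. Its integral over $x$ is a $G$-invariant function of $q$, hence constant. So $\int\Lambda\varphi^\eta_x\,dx=0$.

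The set of $x$ with $r_x<\eta$ and $q\in N_x$ has measure $O(\eta^2)$. On it, (\ref{chain}) gives
\[\Lambda\varphi_x^\eta=-\chi(u_x)\,\kappa''(\log(r_x/\eta))\frac{\theta_x^2}{4r_x^2}+O(\eta^{-1}).\]
Use polar coordinates for the component of $x$ in $P_z$, and $\int\kappa''=1$. We get
\[\lim_{\eta\to0}\int_{r_x\geq\eta}\Lambda\varphi_x\,dx=\frac\pi2\int_{x\perp P_z}\chi(u_x)\,\theta_x^2\,dx'\]
for a smooth positive measure $dx'$. The limit is uniform in $\xi$. It is positive, because the vectors $x\perp P_z$ near $e$ span $P_z^\perp$. Now put
\[\Phi:=\big(1-\beta(r_x/2r_0)\big)\Lambda\varphi_x-\beta(r_x/2r_0)\,C_0\,\tchi(u_x-1).\]
Property (ii) is clear. Since $\Lambda\varphi_x\geq-C_0\tchi(u_x-1)$ for $r_x<\frac12$, we also get (i) and $\int\Phi\,dx\geq\int_{r_x\geq2r_0}\Lambda\varphi_x\,dx-O(r_0^2)$. This gives (iii) for small $r_0$.
\end{proof}

\begin{Def}
An arrangement $\cX$ is \emph{ample} if there is a $\Gamma$-invariant function $a:\cX\to\mathbb{Z}_{>0}$ such that $\sum_{x\in\cX}a_x\Phi(x,\cdot)>0$ on $\mathbb{S}$.
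\end{Def}

\begin{Prop}\label{ample}
Ample arrangements exist. An arrangement containing an ample one is ample, and ampleness is preserved by shrinking $\Gamma$ and by translating by $G_\Q$.
\end{Prop}

\begin{proof}
The second sentence follows from the compactness of $\Gamma\backslash\mathbb{S}$ and the invariance of $\Phi$. For the first, choose a polarisation $x_0$ and put $f=\sum_{x\in\Gamma x_0}\Phi(x,\cdot)\in C(\Gamma\backslash\mathbb{S})$. By unfolding and Lemma \ref{minorant}(iii), $f$ has positive mean on the image of each $G$-orbit.

Following \cite{BS}, consider the functions $Tf$, where $T$ runs over rational convex combinations of the Hecke operators $[\Gamma\gamma\Gamma]$, $\gamma\in G_\Q$, normalised to fix constants. They are bounded and equicontinuous, because $G$ acts on $\mathbb{S}$ by isometries. So their closure is a compact convex set, stable under every $T$. Let $f_0$ be its unique element of least $L^2$-norm. Then $Tf_0=f_0$ for all $T$. Since $Tf_0$ is an average of translates of $f_0$ with the same norm, strict convexity shows that all these translates equal $f_0$. Thus $f_0$ is invariant under $G_\Q$, hence under $G$.

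The operators $T$ preserve orbit means, so $f_0>0$, and therefore $Tf>0$ for some $T$. After clearing denominators, $Tf$ has the form $\sum a_x\Phi(x,\cdot)$.
\end{proof}

\subsection{Adapted charts}

Call a radius $c$ \emph{generic} if, at every $q\in\tD$, the functions $u_x$ with $r_x(q)=0$ and $u_x(q)=c_x$ have linearly independent differentials along the fibre of $\varpi$.

\begin{Lem}\label{generic}
Given $\cX$, there is a normal congruence subgroup of $\Gamma$ for which generic radii exist with values in any prescribed open subinterval of $(3,5)$.
\end{Lem}

\begin{proof}
There are finitely many $\Gamma$-orbits of pairs $x\neq y$ in $\cX$ with $N_x\cap N_y\neq\emptyset$. So a sufficiently deep principal congruence subgroup $\Gamma'$ carries no such $x$ to $y$. For a set $S$ whose $N_x$ have a common point, the numbers $c_x$, $x\in S$, are then independent coordinates on the space of $\Gamma'$-invariant radii. We need $(c_x)_{x\in S}$ to be a regular value of $(u_x)_{x\in S}$ on the fibres over $D_S$. Up to isometry this map does not depend on the fibre. Apply Sard's theorem to the finitely many orbits of $S$.
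\end{proof}

Fix an ample arrangement $\cX$ with multiplicities $a$, and a generic radius $c$. Define $\rho:M\to\R\cup\{\infty\}$ by
\[\rho:=\rho^0+\sum_xa_x\mathbf{1}_{u_x\leq c_x}\,j_x,\qquad\rho^0:=\sum_xa_x\big(\varphi_x-\chi(u_x)j_x\big).\]
The function $\rho^0$ is continuous.

\begin{Prop}\label{chart}
If $\eta$ is small enough, every point of $\tD$ has a neighbourhood $B\times T$ with the following properties. The set $B$ is a coordinate ball in $D$, the map $\varpi$ is the first projection, and $T\subseteq\R^n$ is a product of intervals. Moreover:
\begin{itemize}
\item[(i)] There are a finite set $\Sigma\subseteq\cX$ and functions $\epsilon_x(t)$, $x\in\Sigma$, each equal to $1$ or to some $\mathbf{1}_{t_i\leq0}$, such that
\[\rho(z,t)=\rho^0(z,t)+\sum_{x\in\Sigma}a_x\epsilon_x(t)j_x(z).\]
The set $Z_x\cap(B\times T)$ is $\{\ell_x=0,\ \epsilon_x=1\}$ for $x\in\Sigma$, and is empty otherwise.
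\item[(ii)] Put $f_t:=\prod_{x\in\Sigma}\ell_x^{a_x\epsilon_x(t)}$. The functions $\psi_t:=\rho(\cdot,t)+\log|f_t|$ extend continuously to $B$. They are bounded and strictly psh, uniformly in $t$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $p=(z_0,e_0)$ be the point, and put $\Sigma=\{x:r_x(p)\leq\eta,\ u_x(p)\leq c_x\}$. Let $x_1,\dots,x_k$ be the elements of $\Sigma$ with $u_x(p)=c_x$. By genericity and the compactness of $M$, the fibre differentials of the $u_{x_i}$ at $p$ are linearly independent, uniformly in $p$ and in small $\eta$. Let $y_{k+1},\dots,y_n$ be an orthonormal basis of the negative definite space orthogonal to $P_{z_0}$, $e_0$ and the $x_i$. With $\tau$ centred at $z_0$, put
\[t_i:=u_{x_i}-c_{x_i}\quad(i\leq k),\qquad t_i:=(y_i,\tau(z)^{-1}e)\quad(i>k).\]
Then $(z,t)$ is a coordinate system near $p$, and (i) holds on a small enough neighbourhood. The continuity and boundedness in (ii) follow from (i).

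Next we compare the slices $t=\mathrm{const}$ with the standard ones. For $(q,\xi)\in\mathbb{S}$ let
\[A(q):=\{y\in\cX:r_y(q)\leq2\eta,\ u_y(q)\leq6\},\qquad\Theta:=\sum_{y\in A(q)}\theta_y.\]
Along the standard slice through $p$ the $t_i$ with $i>k$ vanish. By (\ref{du}), the others satisfy $\partial t_i=O(\eta)$ and $\Lambda t_i=O(\eta+\theta_{x_i})$. By the chain rule the slice $t=0$ therefore satisfies (\ref{control}) at $p$, for every relevant $x$, with $C$ independent of $p$ and $\eta$. Now replace $C$ by $C+1$ and shrink the neighbourhood. By continuity, (\ref{control}) holds at each of its points $q$ for the slice $s$ on which $t$ is constant.

Let $q$ lie off the divisors $r_x=0$ with $q\in N_x$. Along $s$ the function $\rho$ is a sum of boundedly many terms $a_x(\varphi_x+(\epsilon-\chi(u_x))j_x)$, with constants $\epsilon\geq\chi(u_x(q))$. Assume $2\eta<r_0$. We treat the terms with $r_x\geq r_0$ by Lemma \ref{minorant}(i) and (\ref{control}). We treat those with $r_x<r_0$ by Lemmas \ref{near} and \ref{minorant}(ii), noting that terms with $u_x>7$ vanish. This gives
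\[\Lambda_s\rho\geq\sum_xa_x\Phi(x,q,\xi)+\sum_{y\in A(q)}\frac{\theta_y^2}{16\eta}-C''|\log\eta|(\eta+\Theta),\]
with $C''$ independent of $\eta$. The first sum is at least some $\delta_0>0$, by ampleness. The rest is at least $-O(\eta\log^2\eta)$, by completing squares. So $\Lambda_s\rho\geq\delta_0/2$ for small $\eta$.

Off the divisors $\log|f_t|$ is pluriharmonic, and a continuous function that is psh off a divisor is psh. This proves (ii).
\end{proof}

\section{A vanishing theorem}\label{s3}

We keep $\cX,a,c$ and fix $\eta$ as in Proposition \ref{chart}. Let $J\subseteq\varpi^{-1}\cO_D$ be the ideal sheaf whose stalk at $q$ is generated by $\prod_{x:\,q\in Z_x}\ell_x^{a_x}$. Put $\cW_k:=J^k\varpi^{-1}\cW$. The goal of this section is the following result.

\begin{Thm}\label{vanishing}
For all large $k$ we have $H^i(M,\cW_k)=0$ for $i\leq n$.
\end{Thm}

\subsection{A lemma in several complex variables}

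Let $B\subseteq\C^{n+1}$ be a ball and $\psi$ a continuous function on $B$. Let $\cG(\psi)$ be the sheaf of sequences $(h_k)_{k\geq0}$ of holomorphic functions which, near each point, satisfy $|h_k|\leq Ce^{-k(\psi+\varepsilon)}$ for some $C,\varepsilon>0$.

\begin{Lem}\label{scv}
If $\psi_0\leq\psi_1$ are continuous and psh, then $H^i_c(B,\cG(\psi_0)/\cG(\psi_1))=0$ for $i\leq n$.
\end{Lem}

\begin{proof}
Let $K_j=\{(z,\zeta)\in B\times\C:|\zeta|\leq e^{\psi_j(z)}\}$, and let $\mathrm{pr}$ be the projection to $B$. It is proper on $K_j$, and its fibres have bases of Stein neighbourhoods. Sending $(h_k)$ to $\sum h_k\zeta^k$ therefore identifies $\cG(\psi_j)$ with $R\mathrm{pr}_*((\cO_{B\times\C})_{K_j})$. Hence
\[H^i_c(B,\cG(\psi_0)/\cG(\psi_1))\cong H^{i+1}_c(K_1\smallsetminus K_0,\cO).\]

The substitution $\zeta'=1/\zeta$ identifies $K_1\smallsetminus K_0$ with $\Omega_0\smallsetminus\Omega_1$, where $\Omega_j=\{|\zeta'|<e^{-\psi_j(z)}\}$. Each $\Omega_j$ is Stein of dimension $n+2$. By Serre duality $H^l_c(\Omega_j,\cO)$ vanishes for $l\leq n+1$, and is dual to $\cO(\Omega_j)$ for $l=n+2$. Expansion in powers of $\zeta'$ shows that $\cO(\Omega_0)$ is dense in $\cO(\Omega_1)$. So $H^{n+2}_c(\Omega_1,\cO)\to H^{n+2}_c(\Omega_0,\cO)$ is injective. The long exact sequence now gives $H^l_c(\Omega_0\smallsetminus\Omega_1,\cO)=0$ for $l\leq n+1$.
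\end{proof}

\subsection{Sheaves of sequences}

Cover $M$ by finitely many charts as in Proposition \ref{chart}, each relatively compact in a larger one. We may assume that on each of them $\cW$ is trivial and $|\ell_x|\leq1$. Choose a Hermitian metric on the pullback of $\cW$ to $M$.

For a continuous function $g$ on $M$, let $\cF(g)\subseteq\prod_{k\geq0}\cW_k$ be the sheaf of sequences $(s_k)$ which, near each point, satisfy
\[|s_k|\leq Ce^{-k(\rho+g+\varepsilon)}\quad\text{for some }C,\varepsilon>0.\]
In a chart, division by $f_t^k$ gives an isomorphism
\begin{equation}\label{slice}
\cF(g)|_{B\times\{t\}}\cong\cG(\psi_t+g(\cdot,t))^{\mathrm{rk}\,\cW}.
\end{equation}
Indeed, germs of sections are constant in the $T$-direction, so we only need to know that a bound on the slice implies a bound nearby. For $t'$ near $t$ we have $\epsilon_x(t')\leq\epsilon_x(t)$. Since $j_x\geq0$, it follows that $\rho(\cdot,t')\leq\rho(\cdot,t)+o(1)$ as $t'\to t$. The same argument shows that each $\cW_k$ is a direct summand of $\cF(g)$.

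\begin{Prop}\label{bump}
For real numbers $b'\geq b$ and $i\leq n$, the map $H^i(M,\cF(b'))\to H^i(M,\cF(b))$ is surjective.
\end{Prop}

\begin{proof}
Let $g_0\leq g_1$ be continuous functions whose difference has compact support in a chart $B\times T$. Suppose that $\psi_t+g_0$ and $\psi_t+g_1$ are psh on $B$ for all $t$. The sheaf $\mathcal{Q}=\cF(g_0)/\cF(g_1)$ has compact support in the chart. The stalks of its direct images with proper supports on $T$ are the groups $H^l_c(B\times\{t\},\mathcal{Q})$. These vanish for $l\leq n$, by (\ref{slice}) and Lemma \ref{scv}. So $H^i(M,\mathcal{Q})=0$ for $i\leq n$, and $H^i(M,\cF(g_1))\to H^i(M,\cF(g_0))$ is surjective.

Let $\beta_1,\dots,\beta_m$ be a smooth partition of unity subordinate to the charts. By Proposition \ref{chart}(ii), for some $\delta>0$ independent of $b$, the above applies to consecutive terms of the sequence $b+\delta(\beta_1+\dots+\beta_l)$, $0\leq l\leq m$. This proves the claim for $b'=b+\delta$. The general case follows by iteration.
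\end{proof}

We also need to represent classes on one fixed cover.

\begin{Prop}\label{cover}
There is a finite open cover $\mathfrak{U}$ of $M$ such that, for all $b\in\R$ and $i\leq n$, every class in $H^i(M,\cF(b))$ is represented by a \v{C}ech cocycle on $\mathfrak{U}$.
\end{Prop}

\begin{proof}
By a \emph{box} we mean a subset $B'\times T'$ of one of our charts, where $B'$ is a ball and $T'$ is a product of open intervals. Let $A$ bound all the $|\psi_t|$. We claim that for a box $U$ and $l>0$ the map
\begin{equation}\label{box}
H^l(U,\cF(b+A+1))\to H^l(U,\cF(b-A))
\end{equation}
is zero.

On the chart, define $\mathcal{H}(b)$ like $\cF(b)$, but with $-\log|f_t|$ in place of $\rho$. Then $\cF(b+A)\subseteq\mathcal{H}(b)\subseteq\cF(b-A)$. Choose $t^0\in T'$ with $t^0_i=0$ whenever the $i$-th interval contains $0$. Identify $T'$ with $\R^n$ coordinate by coordinate, sending $t^0$ to the origin. The $\epsilon_x$ are constant on open rays, so $\mathcal{H}(b)$ is a conic sheaf. By \cite[Proposition 3.7.5]{KS},
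\[H^l(U,\mathcal{H}(b))\cong H^l(B'\times\{t^0\},\mathcal{H}(b))\cong H^l(B',\cG(b))^{\mathrm{rk}\,\cW}.\]
The map $H^l(B',\cG(b+1))\to H^l(B',\cG(b))$ factors through the cohomology of the Stein manifold $B'\times\{|\zeta|<e^{b+1}\}$. This proves the claim.

Choose finite covers $\mathfrak{U}_0,\dots,\mathfrak{U}_n$ by boxes, each a star refinement of the previous one. Every nonempty intersection in $\mathfrak{U}_{m+1}$ lies in a box contained in the corresponding intersection in $\mathfrak{U}_m$. Consider the map of \v{C}ech-to-derived spectral sequences from $(\mathfrak{U}_m,\cF(b+2A+1))$ to $(\mathfrak{U}_{m+1},\cF(b))$. By (\ref{box}) it vanishes on $E_1^{p,l}$ for $l>0$. So it sends the $p$-th step of the filtration of $H^i$ into the $(p+1)$-st for $p<i$. The $i$-th step consists of the classes of \v{C}ech cocycles. Hence the image of $H^i(M,\cF(b+n(2A+1)))$ in $H^i(M,\cF(b))$ is represented on $\mathfrak{U}:=\mathfrak{U}_n$. By Proposition \ref{bump} that image is everything.
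\end{proof}

\subsection{Proof of Theorem \ref{vanishing}}

Fix $i\leq n$ and shrinkings $\mathfrak{V}\Subset\mathfrak{V}'\Subset\mathfrak{U}$. Let $E_k$ and $E'_k$ be the Banach spaces of $i$-cocycles of $\cW_k$ on $\mathfrak{V}$ and $\mathfrak{V}'$ with finite norm $\sup|s|e^{k\rho}$. Both surject onto $H^i(M,\cW_k)$, by Proposition \ref{cover}. Let $E_k^0\subseteq E_k$ be the kernel.

The Cartan--Serre argument shows that $E_k^0$ is closed. Namely, take a cofinal sequence of finite refinements of $\mathfrak{V}$. On the $m$-th one, let $P_m$ be the Banach space of pairs consisting of an element of $E_k$ and a primitive of finite norm. Then $E_k^0$ is the union of the images of the $P_m$. By Baire's theorem and the open mapping theorem, $E'_k\oplus P_m\to E_k$ is surjective for some $m$. The map $E'_k\to E_k$ is compact, by Montel's theorem. By Schwartz's theorem the image of $P_m$ is closed and of finite codimension, and hence so is $E_k^0$.

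We claim that for large $k$ every $s\in E_k$ of norm at most $1$ lies within $\frac12$ of $E_k^0$. Otherwise choose counterexamples $s_k$ for infinitely many $k$, and put $s_k=0$ for the other $k$. Then $(s_k)$ is a cocycle for $\cF(-1)$. By Propositions \ref{bump} and \ref{cover}, it is cohomologous to a cocycle $(s'_k)$ for $\cF(1)$ on $\mathfrak{U}$. By compactness the norm of $s'_k$ in $E_k$ is $O(e^{-k})$. Since $s_k-s'_k\in E^0_k$, this is a contradiction.

By Riesz's lemma, $E_k^0=E_k$ for large $k$. Thus $H^i(M,\cW_k)=0$.\qed

\section{A weak Lefschetz theorem}\label{s4}

We now compare $\varpi^{-1}\cW/\cW_k$ with the simplicial object of Section \ref{NL}. The divisors need not have normal crossings, so the comparison holds only for inverse systems.

\begin{Thm}\label{Lefschetz}
Let $\cX$ be ample and $c$ generic, and write $H^i_N=H^i_N(\Gamma,\cX,c;\cW)$.
\begin{itemize}
\item[(i)] For $i\leq n$ and large $N$, the map $H^i_\Gamma(D,\cW)\to H^i_N$ is injective.
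\item[(ii)] For $i<n$ and every $N$, its image equals the image of $H^i_{N'}\to H^i_N$ for all large $N'$.
\end{itemize}
In particular $H^i_\Gamma(D,\cW)\cong\varprojlim_NH^i_N$ for $i<n$.
\end{Thm}

\begin{proof}
Define a complex of sheaves on $M$ by
\[\mathcal{C}_N^p:=\bigoplus_{S\in\cX^{p+1}}\big(\varpi^{-1}(\cW/I_S^N\cW)\big)_{Z_S},\]
with the \v{C}ech differential. The sum is locally finite. The maps from the nonempty $Z_S$ to $D_S$ are proper with contractible fibres. Hence $H^i(M,\mathcal{C}_N^\bullet)=H^i_N$. Let $\mathcal{K}_N$ be the augmented complex $\varpi^{-1}\cW\to\mathcal{C}^0_N\to\mathcal{C}^1_N\to\cdots$, starting in degree $0$. There is a map $\cW_N\to\mathcal{K}_N$. We claim that the cohomology sheaves of its cone are pro-zero.

Consider a point $q=(z,e)$, and trivialise $\cW$. Let $\Sigma=\{x:q\in Z_x\}$, $R=\cO_{D,z}$ and $b_x=\ell_x^{a_x}$. Passing to alternating cochains, the stalk of $\mathcal{K}_N$ is a sum of copies of the total complex of the cube
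\[S\mapsto R/I_S^N\qquad(S\subseteq\Sigma,\ I_\emptyset=0).\]
Compare it with the cube of Koszul complexes $S\mapsto\mathrm{Kos}(b_x^N:x\in S)$. The total complex of the latter is
\[\bigotimes_{x\in\Sigma}\big[R\to\mathrm{Kos}(b_x^N)\big]\simeq\bigotimes_{x\in\Sigma}b_x^NR=J^N_q.\]
The ideals $(b_x^N:x\in S)$ are cofinal with the $I_S^N$, and higher Koszul homology is pro-zero \cite[Expos\'e II]{SGA2}. This proves the claim at $q$.

The bounds are uniform in $q$. Indeed they can be computed in the polynomial ring on the span of $\Sigma$, over which $R$ is flat, and there are finitely many $\Sigma$ modulo $\Gamma$. The cohomology sheaves also vanish outside a bounded range of degrees. So the inverse systems $H^i(M,\cW_N)$ and $H^i(M,\mathcal{K}_N)$ differ by pro-zero kernels and cokernels.

By Theorem \ref{vanishing}, the system $H^i(M,\mathcal{K}_N)$ is therefore pro-zero for $i\leq n$. Both assertions follow from the exact sequences
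\[H^i(M,\mathcal{K}_N)\to H^i_\Gamma(D,\cW)\to H^i_N\to H^{i+1}(M,\mathcal{K}_N).\qedhere\]
\end{proof}

\section{Rational structures and automorphic forms}\label{s5}

Call a class in $H^i_\Gamma(D,\cW)$ \emph{arithmetic} if its image in $H^i_N(\Gamma,\cX,4;\cW)$ is defined over $\Qb$ for every arrangement $\cX$ and every $N$. Here $4$ denotes the constant radius. We can now prove the main theorem.

\begin{Thm}\label{main}
For $i<n$, the arithmetic classes form a $\Qb$-structure on $H^i_\Gamma(D,\cW)$. Arithmeticity can be tested on a single ample arrangement and a single large $N$. In degrees less than $n$, the following maps are defined over $\Qb$:
\begin{itemize}
\item[(i)] restriction and corestriction between congruence subgroups, translation by $G_\Q$, and hence all Hecke operators;
\item[(ii)] cup products, and the maps induced by homogeneous differential operators defined over $\Qb$;
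\item[(iii)] restriction to $H^i(\Gamma_S\backslash D_S,\cW|_{D_S})$ with its canonical $\Qb$-structure, for every nonempty tuple $S$ of polarisations.
\end{itemize}
\end{Thm}

\begin{proof}
Let $\cX$ be ample. By Lemma \ref{generic} there is a normal congruence subgroup $\Gamma'$ with generic radii $c'<4<c''$. We have maps
\[H^i_{\Gamma'}(D,\cW)\to H^i_{N'}(\Gamma',\cX,c'')\to H^i_N(\Gamma',\cX,4)\to H^i_N(\Gamma',\cX,c'),\]
and the last two are defined over $\Qb$. By Theorem \ref{Lefschetz}(i) for $c'$, the first space injects into the third for large $N$. By Theorem \ref{Lefschetz}(ii) for $c''$, its image there equals the image of the second space for large $N'$. So the image is defined over $\Qb$. Taking $\Gamma/\Gamma'$-invariants, we see that $H^i_\Gamma(D,\cW)$ maps isomorphically onto a subspace of $H^i_N(\Gamma,\cX,4)$ defined over $\Qb$. It inherits a $\Qb$-structure.

If we enlarge $\cX$ or $N$, the two subspaces obtained are related by a bijection defined over $\Qb$, so the structure does not change. Any arrangement is contained in an ample one that contains $\cX$. Hence the rational vectors are exactly the arithmetic classes.

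The compatibilities follow from Proposition \ref{alg}. In (i), corestriction followed by restriction to a small normal subgroup is a sum of translations. In (iii), choose $\cX$ to contain some $x\in S$; the map then factors through the Shimura variety $\Gamma_x\backslash D_x$.
\end{proof}

The proof shows that any other constant radius in $(3,5)$ gives the same structure.

\begin{Cor}\label{Hecke}
Let $\Pi=\Pi_\infty\otimes\Pi_f$ be an automorphic representation of $\bG(\mathbb{A})$. Suppose that $H^i_{(\fq,K_q)}(\Pi_\infty\otimes W)\neq0$ for some homogeneous vector bundle $\cW$ and some $i<n$. Then the Hecke modules $\Pi_f^{\mathbb{K}}$ are defined over $\Qb$. In particular the Hecke eigenvalues of $\Pi$ are algebraic.
\end{Cor}

\begin{proof}
We may assume that $\mathbb{K}$ is neat. By Proposition \ref{aut}, $H^i_{(\fq,K_q)}(\mathcal{A}(\bG)^{\mathbb{K}}\otimes W)$ is a finite sum of spaces $H^i_\Gamma(D,\cW)$. The Hecke algebra acts by sums of composites of the maps in Theorem \ref{main}(i). So this is a finite-dimensional Hecke module defined over $\Qb$, and the same holds for its simple constituents. If $\Pi_f^{\mathbb{K}}\neq0$, it is one of them.
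\end{proof}

Finally we determine which discrete series and limits meet this hypothesis. Let $n=2m\geq4$. We ignore the compact factor of $G$, whose representation can be absorbed into $W$. Then $K=\SO(3)\times\SO(2m)$ and $K_q=\SO(2)\times\SO(2m)$ share a maximal torus $T$. Choose coordinates in which the nilradical of $\fq$ has roots $\varepsilon_0$ and $\varepsilon_0\pm\varepsilon_i$, $1\leq i\leq m$. The compact roots are $\pm\varepsilon_0$ and $\pm\varepsilon_i\pm\varepsilon_j$ with $i,j\geq1$.

A discrete series or non-degenerate limit $\pi$ is given by half-odd integers
\[\lambda=(\lambda_0;\lambda_1,\dots,\lambda_m),\qquad\lambda_0>0,\quad\lambda_1>\dots>\lambda_{m-1}>|\lambda_m|,\]
and a positive system $\Psi$ for which $\lambda$ is dominant. It is a limit exactly when $\lambda_0=|\lambda_i|$ for some $i\geq1$. Let $t(\pi)$ be the number of roots $-\varepsilon_0\pm\varepsilon_i$ in $\Psi$. This counts the $i$ with $|\lambda_i|>\lambda_0$, a tie being decided by $\Psi$. Let $\delta$ be half the sum of the standard positive roots. Let $W$ be the irreducible representation of the Levi factor of $\fq$ whose dual has highest weight $\nu_0-\delta$, where $\nu_0=(-\lambda_0;|\lambda_1|,\dots,|\lambda_m|)$.

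\begin{Prop}\label{LDS}
The space $H^i_{(\fq,K_q)}(\pi\otimes W)$ is one-dimensional for $i=m+1+t(\pi)$, and is zero otherwise. So Corollary \ref{Hecke} applies whenever $t(\pi)\leq m-2$.
\end{Prop}

\begin{proof}
Let $\mathfrak{n}\subseteq\fq$ be spanned by the standard positive root spaces. We use the theorem of Schmid \cite{Schmid}, extended to non-degenerate limits by Williams \cite{Williams}. It says that the weights of $H^*(\mathfrak{n},\pi)$ are the $w\lambda-\delta$, for $w$ in the Weyl group of $K$. Each occurs once, in degree
\[\#\{\alpha>0\text{ compact},\ \alpha\notin w\Psi\}+\#\{\alpha>0\text{ noncompact},\ \alpha\in w\Psi\}.\]
The Bernstein--Gelfand--Gelfand resolution of $W^*$ gives a spectral sequence
\[\bigoplus_{v\in W(B_m),\ \ell(v)=a}H^b(\mathfrak{n},\pi)_{v\nu_0-\delta}\ \Rightarrow\ H^{a+b}_{(\fq,T)}(\pi\otimes W).\]
The weights $\nu=v\nu_0$ that contribute form one orbit under $W(D_m)$. For such a $\nu$ we count $a+b$ root by root. The root $\varepsilon_0$ contributes $1$, and the roots $\varepsilon_0\pm\varepsilon_i$ contribute $t(\pi)$ in total. Each $\varepsilon_i$ with $i\geq1$ contributes $1$, either to $a$ or to $b$. A positive root $\alpha$ of $D_m$ contributes $2$ if $(\alpha,\nu)<0$, and $0$ otherwise.

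All these degrees have the same parity, so the spectral sequence degenerates. Thus $H^*_{(\fq,T)}(\pi\otimes W)$ has the Betti numbers of $K_q/T$, shifted by $m+1+t(\pi)$. There is also a spectral sequence from $H^*_{(\fq,K_q)}(\pi\otimes W)\otimes H^*(K_q/T)$ to this space. Comparing the lowest and highest nonzero degrees gives the result.
\end{proof}

\begin{Rmk}\label{Maass}
The bound $i<n$ cannot be improved without settling a well-known open problem. Let $n=1$ and $\cW=\cO(-1)$. Then $\check D\cong\mathbb{P}^1\times\mathbb{P}^1$, the bundle $\cW$ is acyclic on it, and $\check D\smallsetminus D$ is the totally real sphere of real null lines. So $R\Gamma(D,\cW)[1]$ is the space of hyperfunctions on the null cone that are homogeneous of degree $-1$. By the Poisson transform \cite{Helgason}, $H^1_\Gamma(D,\cW)$ is the Laplace eigenspace of eigenvalue $1$ on the hyperbolic $3$-manifold with fundamental group $\Gamma$. For suitable $V$ and $\Gamma$ it contains transfers of base changes of Maass forms of eigenvalue $\frac14$. Theorem \ref{Lefschetz}(i) embeds this eigenspace into a space defined over $\Qb$, but it does not describe the image.
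\end{Rmk}

\end{document}
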